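\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Local boundary regularity for the Navier--Stokes equations\\
from the velocity at the final time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A suitable weak solution is shown to be regular at the final time, up to the flat part of
the boundary, if its final velocity is small on a set of positive measure. The required
smallness depends only on that measure and on the size of the solution at a single scale.
No critical norm is assumed to be finite.
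\end{abstract}

\section{Introduction}

This paper concerns the regularity of weak solutions to the three dimensional
Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tv+v\cdot\nabla v-\Delta v=-\nabla p,\qquad \dv v=0,
\end{equation}
in the interior and near a flat no-slip boundary. Escauriaza, Seregin and \v Sver\'ak
\cite{ESS} proved interior regularity for solutions that stay bounded in $L_3$. This was
extended to flat and curved boundaries in \cite{S05} and \cite{MS}, and to Lorentz spaces
in \cite{WZ} and \cite{Ph}. Our starting point is the following result of Barker \cite{Ba}.

\begin{theorem}\label{barker}
Let $v\in L_{2,\infty}\cap W^{1,0}_2(Q^+(2))$ and $p\in L_{3/2}(Q^+(2))$ solve \eqref{NS}
in distributions, with $v=0$ on $\{x_3=0\}$. If $v\in L_\infty(-4,0;L^{3,q}(B^+(2)))$ and
$3\le q<\infty$, then $v$ is H\"older continuous in the closure of $Q^+(1/2)$.
\end{theorem}

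Our notation is as follows. We write $L_{s,l}$ for $L_l$ in time with values in $L_s$,
$W^{1,0}_{s,l}$ for $L_l$ in time with values in $W^1_s$, and $L^{s,q}$ for the Lorentz
spaces. The mean of $f$ over a set $S$ is $[f]_S$. For $z=(x,t)$ with $x_3\ge0$, let
\[
\Omega(x,r)=B(x,r)\cap\R^3_+,\qquad Q(z,r)=\Omega(x,r)\times]t-r^2,t[.
\]
These are full balls and cylinders when $x_3\ge r$. We put $B^+(r)=\Omega(0,r)$,
$Q^+(r)=Q(0,r)$ and
\[
C(z,r)=\frac1{r^2}\int_{Q(z,r)}|v|^3,\qquad
D(z,r)=\frac1{r^2}\int_{Q(z,r)}|p-[p]_{\Omega(x,r)}|^{3/2}.
\]
A pair $(v,p)$ is a \emph{suitable weak solution} in $Q(z_0,R)$ if
$v\in L_{2,\infty}\cap W^{1,0}_2$, $p\in L_{3/2}$, \eqref{NS} holds in distributions,
$v=0$ on the flat part $B(x_0,R)\cap\{x_3=0\}$ (which may be empty), and
\[
\int\phi|v|^2(x,t)\,dx+2\int^t\!\!\int\phi|\nabla v|^2\le
\int^t\!\!\int|v|^2(\partial_t\phi+\Delta\phi)+v\cdot\nabla\phi\,(|v|^2+2p)
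\]
for almost all $t$ and all smooth $\phi\ge0$ vanishing near the parabolic boundary of
$B(x_0,R)\times]t_0-R^2,t_0[$. We use the representative of $v$ that is weakly continuous
in $L_2$ up to the final time. A time is \emph{admissible} if at that time $v$ is strongly
continuous from the right in $L_2(\Omega(x_0,R'))$ for all $R'<R$. Almost every time is
admissible, and the local energy inequality can be started at any admissible time. A point
$z$ is \emph{regular} if $v$ is bounded in some $Q(z,r)$.

Theorem \ref{barker} has since been strengthened in two ways. Seregin \cite{S19}, following
Choe, Wolf and Yang \cite{CWY}, assumes that $v\in L_\infty(L^{3,\infty})$ and that, for some
$r$, $|v(\cdot,0)|\le\eps/r$ on all but a small fraction of $B^+(r)$. Albritton and Barker
\cite{AB} treat a first singular time and allow curved boundaries. They assume an
$L^{3,\infty}$ bound along a sequence of times, and local smallness of the final velocity in
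$L^{3,\infty}$. For the Cauchy problem, $L_3$ can be replaced by $\dot B^{-1+3/s}_{s,q}$ with
$3<s,q<\infty$, see \cite{GKP}. All these results need a bound for a critical norm before
the final time. Our main theorem removes that assumption.

\begin{theorem}\label{main}
For all $M,\gamma>0$ there is $\eps=\eps(M,\gamma)\in]0,1[$ with the following property.
Let $(v,p)$ be a suitable weak solution in $Q^+(2)$ with
\begin{equation}\label{size}
\int_{Q^+(2)}|v|^3+|p|^{3/2}\le M.
\end{equation}
Suppose that
\begin{equation}\label{small}
|\{x\in B^+(1):|v(x,0)|\le\eps\}|\ge\gamma\qquad\text{or}\qquad
\|v(\cdot,0)\|_{W^{-1}_2(B^+(1))}\le\eps.
\end{equation}
Then $v$ is H\"older continuous, and $|v|\le1/\eps$, in the closure of
$B^+(1)\times]-\eps^2,0[$. The same holds with balls in place of half balls.
\end{theorem}

Every suitable weak solution satisfies \eqref{size} for some $M$, and $\gamma$ may be
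arbitrarily small. As far as we know, the theorem is new also in the interior. Rescaling
leads to a pointwise criterion.

\begin{corollary}\label{cor}
For every $M>0$ there is $\eps_1(M)>0$ with the following property. Let $(v,p)$ be a suitable
weak solution in $Q(z_0,R)$, where $z_0=(x_0,0)$ and either $x_{03}=0$ or $x_{03}\ge R$.
Assume one of the following:
\begin{enumerate}
\item[(a)] $\liminf_{r\to0}\,(C+D)(z_0,r)<M$;
\item[(b)] there are admissible times $t_k\uparrow0$ with
$\int_{\Omega(x_0,r)}|v(x,t_k)|^2dx\le Mr$ for $\sqrt{-t_k}\le r\le R$.
\end{enumerate}
If $\limsup_{r\to0}r^{-2}\int_{\Omega(x_0,r)}|v(x,0)|\,dx<\eps_1(M)$, then $z_0$ is regular.
In particular, $z_0$ is regular if $v(\cdot,0)\in L^{3,q}$ near $x_0$ for some $q<\infty$.
\end{corollary}

An $L^{3,\infty}$ bound at the times $t_k$ implies (b). The solutions in
Theorem \ref{barker} are locally suitable and lie in $L^{3,q}$ at every time
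\cite[Proposition 3.1]{Ba}. Hence the corollary contains Theorem \ref{barker}, as well as
the flat case of the result of \cite{AB}. Corollary \ref{besov} gives an application to the
endpoint Besov spaces $\dot B^{-1}_{\infty,q}$, $q<\infty$. We do not treat curved boundaries,
and $\eps$ is not explicit. Nor do we claim that $v\in L_\infty(L^{3,\infty})$ alone gives
regularity: a final velocity of size $1/|x|$, as expected for discretely self-similar blow-up,
is not excluded. (According to \cite[Section 1.3]{LR26}, discretely self-similar blow-up has
been announced by Alp\"oge and Buckmaster.)

Theorem \ref{main} follows by compactness from the next statement.

\begin{theorem}\label{rigid}
Let $(u,p)$ be a suitable weak solution in $Q((x_0,0),R)$. Suppose that $\curl u(\cdot,0)$
vanishes to infinite order at one interior regular point. Then every point $(x,0)$ with
$x\in B(x_0,R)$ and $x_3\ge0$ is regular.
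\end{theorem}

Let us explain the obstacle and the method. In the earlier proofs the critical norm makes a
blow-up limit decay at spatial infinity, so that backward uniqueness applies to its vorticity.
We work on a bounded domain, where backward uniqueness without boundary conditions fails even
for the heat equation. Instead we follow, as $t\uparrow0$, the edge of a ball in which the
vorticity is negligible. A weighted energy inequality, valid across singular times, bounds the
retreat of this edge in terms of the dissipation, which is integrable in time. A Carleman
estimate forces the edge to advance by about $1/\log(1/T)$ during the time interval
$[-4T,-T/2]$, unless the dissipation is of that size too. These numbers are not summable over
dyadic $T$. So the edge passes every interior point. At the wall, the vorticity is pushed into
a layer that is too thin to sustain a singularity.

Several ideas are borrowed. Control of the total speed by the dissipation goes back to
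\cite{FGT}, and was combined with moving cut-offs by Tao \cite{T13}. Carleman estimates on
short intervals of regularity appear in \cite{T21} and \cite{BP}. Lei and Ren \cite{LR24} gain
a logarithm by pigeonholing the dissipation. Convexifying a Carleman weight according to the
coefficients is a device used by Koch and Tataru \cite{KT}. We split the pressure near the wall
as Seregin does in \cite{S02}.

\section{Local interior regularity for vanishing final vorticity}

We write $\omega=\curl u$. The letter $c$ denotes universal constants, and $c_\theta$ depends
only on $\theta$. We use three known facts.
\begin{enumerate}
\item[(F1)] \cite[Propositions 4.1 and 5.1]{S19}. Let $x_3=0$ or $x_3\ge r$. For each $Z$ there
are $\eps_*(Z),c_*(Z)>0$ such that, if $C(z,r)<\eps_*$ and $D(z,r)<Z$, then $u$ is H\"older
continuous and $|u|\le c_*/r$ in the closure of $Q(z,r/2)$. If $x_3\ge r$, then also
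$|\nabla u|\le c_*/r^2$ there.
\item[(F2)] \cite{CKN,LS}. The interior regular points form a relatively open set, on which all
spatial derivatives of $u$ are continuous. At each time, including the final one, the interior
singular points have zero one dimensional Hausdorff measure.
\item[(F3)] \cite[Theorem 4.1]{ESS}. Let $f,\nabla f,\nabla^2f,\partial_tf$ belong to
$L_2(B(x_1,r)\times]-r^2,0[)$. If $|\partial_tf-\Delta f|\le C_0(|f|+|\nabla f|)$ and
$|f|\le C_n(|x-x_1|+\sqrt{|t|})^n$ for all $n\ge1$, then $f(\cdot,0)=0$ in $B(x_1,r)$.
\end{enumerate}

The first lemma is a version of the pressure decay estimate of \cite{S02}. Its proof is in the
Appendix.

\begin{lemma}\label{stokes}
Let $(n,s,l)$ be $(\frac32,\frac98,\frac32)$ or $(2,\frac65,\frac54)$. Let
$w\in W^{1,0}_{s,l}$ and $q\in L_{n,l}$ solve $\partial_tw-\Delta w+\nabla q=f\in L_{s,l}$,
$\dv w=0$ in $Q(z,1)$, with $w=0$ on the flat part. Then, for $0<\theta\le1/32$,
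\[
\|q-[q]_{\Omega(x,\theta)}\|_{L_{n,l}(Q(z,\theta))}\le
c\theta^{\frac3n+\frac56}\|q-[q]_{\Omega(x,1)}\|_{L_{n,l}}
+c\big(\|w\|_{W^{1,0}_{s,l}}+\|f\|_{L_{s,l}}\big),
\]
where the norms on the right are taken over $Q(z,1)$.
\end{lemma}

For a fixed centre $z$, put $P=D^{2/3}$ and
\[
A(r)=\frac1r\sup_{t-r^2<s<t}\|u(s)\|^2_{L_2(\Omega(x,r))},\qquad
E(r)=\frac1r\int_{t-r^2}^t\|\nabla u\|^2_{L_2(\Omega(x,r))}+\|u\|^2_{L_6(\Omega(x,r))}\,ds.
\]
H\"older's inequality and the local energy inequality give
\begin{equation}\label{CAE}
C\le cA^{1/2}E,\qquad (A+E)(r/2)\le c\,(C^{2/3}+C+C^{1/3}P)(r).
\end{equation}
Since $\|u\cdot\nabla u\|_{9/8}\le\|\nabla u\|_2\|u\|_2^{2/3}\|u\|_6^{1/3}$,
Lemma \ref{stokes} gives
\begin{equation}\label{Pdecay}
P(\theta r)\le c\theta^{3/2}P(r)+c_\theta(E^{1/2}+A^{1/3}E^{2/3})(r).
\end{equation}

\begin{lemma}\label{epsreg}
There is a universal $\eps_0>0$ with the following property. Let $x_3=0$ or $x_3\ge R$, and
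let $r\le R$. If $C(z,r')\le\eps_0$ for all $r'\in[r,R]$ and $rP(z,R)\le R$, then the
conclusions of (F1) hold in $Q(z,r/2)$ with a universal $c_*$.
\end{lemma}

\begin{proof}
By \eqref{CAE} and \eqref{Pdecay},
$P(\theta r'/2)\le(c\theta^{3/2}+c_\theta\eps_0^{1/3})P(r')+c_\theta$. Choose $\theta$ and then
$\eps_0$ so that the bracket is at most $\theta/2$. Iteration gives
$P(r)\le c(r/R)P(R)+c\le c$. After decreasing $\eps_0$, (F1) applies.
\end{proof}

We now fix a setting. Let $(u,p)$ be a suitable weak solution in $Q((x_0,0),8)$. Let
$\mathcal C$ be a nonempty compact subset of $\overline B(x_0,2)\cap\{x_3\ge1\}$. For
$\xi\in\mathcal C$, the \emph{depth} of $x$ in the ball $B(\xi,1)\subset\R^3_+$ is
$y=y_\xi(x)=1-|x-\xi|$. With norms taken over $\Omega(x_0,8)$, put
\[
N=1+\sup_t\|u(t)\|_{L_2}^2,\qquad g(t)=1+\|u(t)\|_{W^1_2}^2,\qquad G(t)=\int_t^0g.
\]
Let $\nu\ge100$ and $\rho=1/\nu$. Let $J$ be convolution with a standard radial mollifier
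$j_\rho$ supported in $B(0,\rho)$, and let $m=u-Ju$. By Newton's theorem, the decaying solution
$k_\rho$ of $\Delta k_\rho=\delta_0-j_\rho$ vanishes for $|x|\ge\rho$, and
$|\nabla k_\rho|\le|x|^{-2}$. Hence
\begin{equation}\label{mform}
m=k_\rho*\Delta u=-\curl(k_\rho*\omega),\qquad \omega=\curl m+J\omega.
\end{equation}
Thus $(m,\rho J\omega)$ measures the vorticity at the level of the kinetic energy. Define
\[
\phi_\xi=(e^{\nu y_\xi}-e^3)_+,\quad
\Phi_\xi(t)=N+\int\phi_\xi\big(|m|^2+\rho^2|J\omega|^2\big)dx,\quad
\beta(t)=\frac1\nu\log\sup_{\xi\in\mathcal C}\Phi_\xi(t).
\]
Roughly, $\beta$ is the depth to which the vorticity has penetrated. The following estimate is
proved in the Appendix.

\begin{lemma}\label{front}
There is a universal $c_1$ such that, for admissible $t\ge-1$ and all $s\in[t,0]$,
\[
\Phi_\xi(s)+\int_t^s\!\!\int\phi_\xi|\nabla m|^2\le
\Phi_\xi(t)\exp\Big(c_1\nu\int_t^s(\nu+g)\Big).
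\]
In particular, $\beta(s)\le\beta(t)+c_1\int_t^s(\nu+g)$.
\end{lemma}

Call a point \emph{calm} if it is regular and $|\Delta u|\le1$ at that point. Let $\lambda(s)$
be the least $\lambda\in[0,1]$ such that $B(\xi,1-\lambda)\times\{s\}$ consists of calm points
for every $\xi\in\mathcal C$. Unlike $\beta$, this function does not depend on $\nu$.

\begin{lemma}\label{calm}
Let $\nu$ be large, depending on $(u,p)$. If $t\ge-1$ is admissible and $t+\nu^{-2}\le s\le0$,
then
\begin{equation}\label{lam}
\lambda(s)\le\beta(t)+c_1\int_t^s(\nu+g)+\frac{40\log\nu}\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $y_\xi(x)$ exceed the right hand side, and let $z=(x,s)$. By Lemma \ref{front} and
\eqref{mform},
\[
\|m\|^2_{L_{2,\infty}(Q(z,\rho))}+\int_{Q(z,\rho)}|\nabla m|^2+|\omega|^2\le c\nu^{-40}.
\]
Also $|Ju|\le cN^{1/2}\nu^{3/2}$. Put $r=\nu^{-5}$ and $R=\nu^{-2}$. For $r'\in[r,R]$ we get
\[
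C(z,r')\le cN^{3/2}\nu^{9/2}r'^3+cr'^{-3/2}\nu^{-60}\le\eps_0,\qquad
\frac rRP(z,R)\le c\nu^{-1/3}\|p\|_{L_{3/2}}\le1.
\]
By Lemma \ref{epsreg}, $r|u|+r^2|\nabla u|\le c$ in $Q(z,r/2)$. Interior estimates for the
linear system
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega=\omega\cdot\nabla u-u\cdot\nabla\omega
\end{equation}
now give $|\Delta u(z)|\le cr^{-7/2}\|\omega\|_{L_2(Q(z,r/2))}\le c\nu^{-5/2}\le1$.
\end{proof}

Fix the constants $\kappa=2^{-14}$ and $d=2^{-15}\kappa$, and consider the hypothesis
\begin{equation}\label{H}
\text{for each $\xi\in\mathcal C$, $u$ is regular and $\omega=0$ at all points of }
\overline B(\xi,1-d/8)\times\{0\}.
\end{equation}
The next two lemmas rest on Carleman estimates and are proved in the Appendix. The first gives
exponential decay of the vorticity beyond a fixed depth. The second, stated in rescaled
variables, carries this decay out to the edge of the calm region.

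\begin{lemma}\label{hopf}
Assume \eqref{H}. For all $t<0$ close enough to $0$ and all $\xi\in\mathcal C$,
\[
|\omega(x,t)|\le\exp\Big(-\frac{y_\xi(x)}{64|t|}\Big)\qquad\text{if }y_\xi(x)\ge d/2.
\]
\end{lemma}

\begin{lemma}\label{cone}
Let $c_2\ge1$. Let $\delta>0$ be small, depending on $c_2$, and let $K$ be a large power of two,
depending on $c_2$ and $\delta$. Put $L=\log K$ and $\sigma=\delta/L$. Let $R\in[K/2,K]$ and
$\zeta(x)=R-|x|$. Let $U$ be a suitable weak solution in $B(0,R)\times\{|t|<\kappa K/4\}$, with
vorticity $W$, such that:
\begin{enumerate}
\item[(i)] $\int_{-\tau}^\tau\|U\|^2_{L^{6,2}(B(0,R))}+\|W\|^2_{L_2(B(0,R))}\,dt\le c_2\sigma\tau$
for $0<\tau<\kappa K/4$;
\item[(ii)] $U$ is regular and $|\Delta U|\le K^{-3}$ where $\zeta>c_2(\sigma|t|+L/\sigma)$;
\item[(iii)] $|U|^2+|\nabla U|^2\le c_2\delta^{-1/4}\sigma^2$ where $|t|\le2\sqrt\delta\,\sigma^{-2}$;
\item[(iv)] $|W|\le e^{-\zeta}$ where $\zeta\ge dK/2$.
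\end{enumerate}
Then $|W(x,0)|\le K^3e^{-\zeta(x)/2}$ where $\zeta\ge3$.
\end{lemma}

These lemmas combine as follows.

\begin{pro}\label{key}
Assume \eqref{H}. Then:
\begin{enumerate}
\item[(1)] all points of $B(\xi,1)\times\{0\}$, $\xi\in\mathcal C$, are regular;
\item[(2)] for every small $\eta>0$ there are admissible times $t_k\uparrow0$ and numbers
$\nu_k\to\infty$ such that $g(t_k)\le c\nu_k$, $u(\cdot,t_k)$ has zero trace on the flat part,
and $|\omega(\cdot,t_k)|\le1$ in $B(\xi,1-2\eta/\nu_k)$ for all $\xi\in\mathcal C$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix a small $\eta$ and let $\delta=\eta^8$. For $T=2^{-j}$ put
\[
K=\kappa/T,\qquad L=\log K,\qquad \nu=\delta K/L,\qquad r_0=\eta/\nu.
\]
Below, $T$ is small depending on $\eta$ and $(u,p)$. In particular, $L/\nu\le\nu T$ and
$\nu^{-2}\le T/8$.

\emph{Step 1: choice of $T$.} The function
$\alpha(t)=\sup_{t\le s\le0}\big(\lambda(s)+c_1G(s)\big)$ is bounded and nonincreasing, and $g$
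is integrable. Hence the left hand side of
\begin{equation}\label{goodT}
\alpha(-4T)-\alpha(-T/2)+\int_{-4}^{-T/2}\frac T{|t|}\,g(t)\,dt\le\nu T
\end{equation}
is summable over $j$. The right hand side equals $\delta\kappa/\log(\kappa2^j)$ and is not
summable. So \eqref{goodT} holds for arbitrarily small $T$, and we take such a $T$.

Let $I=[-4T,-T]$, so that $\int_Ig\le4\nu T$. For admissible $t\in I$, \eqref{lam} gives
$\alpha(-T/2)\le\beta(t)+c_1G(t)+c\nu T$. With \eqref{goodT} this yields
\[
\lambda_0:=\sup_I\lambda\le\alpha(-4T)-c_1G(-T)\le\beta(t)+c\nu T.
\]
Hence $b=\min\{\beta,\lambda_0\}$ oscillates by at most $c\nu T$ over the admissible times in
$I$. By \eqref{H} and (F2), $\lambda_0\le d/8$.

\emph{Step 2: choice of a time.} By Lemma \ref{front}, the function
$c_1\int_{-4T}^t(\nu+g)-b(t)$ is nondecreasing on the admissible times in $I$. Its total
increase is at most $c\nu T$. Apply the weak type inequality for the maximal function of a
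measure to its derivative and to $g\,dt$. We find an admissible $t_*\in[-3T,-2T]$ such that
\begin{equation}\label{maxi}
|b(t)-b(t_*)|+\Big|\int_{t_*}^tg\Big|\le c\nu|t-t_*|\qquad\text{for admissible }t\in I.
\end{equation}
Such times form a set of positive measure. So we may also assume that $g(t_*)\le c\nu$ and that
$u(\cdot,t_*)$ has zero trace on the flat part. Let $|s-t_*|\le T/4$. Use
$\lambda(s)\le\lambda_0$, and use \eqref{lam} with an admissible $t\in[s-2\nu^{-2},s-\nu^{-2}]$.
This gives
\begin{equation}\label{conecond}
\lambda(s)\le b(t_*)+c\nu|s-t_*|+cL/\nu.
\end{equation}

\emph{Step 3: a short interval of regularity.} We claim that
\begin{equation}\label{epoch}
r_0|u(x,t)|+r_0^2|\nabla u(x,t)|\le c\qquad\text{if }y_\xi(x)\ge r_0,\quad|t-t_*|\le r_0^2/8.
\end{equation}
Take the centre $z=(x,t_*+r_0^2/8)$. Then $E(r)\le c\nu r$ for $r_0\le r\le1$. This follows from
\eqref{maxi} if $r^2\le T$ and from \eqref{goodT} otherwise. Put $n(r)=\max\{1,\nu r\}$,
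$\tilde A=A/n^2$ and $\tilde P=P/n^{4/3}$. Since $n(\theta r)\ge\theta n(r)$, \eqref{CAE} and
\eqref{Pdecay} give
\[
\tilde A(\theta r)\le c_\theta(1+\tilde A^{1/2}+\tilde A^{1/6}\tilde P)(r),\qquad
\tilde P(\theta r)\le c\theta^{1/6}\tilde P(r)+c_\theta(1+\tilde A^{1/3}(r)).
\]
For a small universal $\theta$, Young's inequality shows that $Y=\tilde A+\tilde P^2$ satisfies
$Y(\theta r)\le Y(r)/2+c$. Also $Y(1)\le1$, because $\nu$ is large. Hence $A(r_0)+P(r_0)\le c$,
and $C(r_0)\le c\eta$ by \eqref{CAE}. Since $x_3\ge r_0$, (F1) gives \eqref{epoch}.

\emph{Step 4: conclusion.} Let $y_*=\max\{r_0,\,b(t_*)-L/\nu\}$. For $\xi\in\mathcal C$ put
\[
U(x,t)=K^{-1}u(\xi+x/K,\ t_*+t/K^2),\qquad R=K(1-y_*).
\]
Then $\sigma=\nu/K$ and $\zeta=K(y_\xi-y_*)$, and the time interval in Lemma \ref{cone}
corresponds to $|t-t_*|<T/4$. The hypotheses of that lemma hold with a universal $c_2$. Indeed,
(i) follows from \eqref{maxi} and the embedding $W^1_2(B(\xi,1))\subset L^{6,2}$. Condition (ii)
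follows from \eqref{conecond}, and (iii) from \eqref{epoch} and $2\sqrt\delta\le\eta^2/8$.
Condition (iv) follows from Lemma \ref{hopf}, since $K\le1/(256T)$. We conclude that
\begin{equation}\label{decay}
|\omega(x,t_*)|\le K^5e^{-K(y-y_*)/2}\qquad\text{if }y=y_\xi(x)\ge y_*+3/K.
\end{equation}
Since $K\rho=L/\delta$, \eqref{decay} and \eqref{mform} give
$|m|+\rho|J\omega|\le e^{-K(y-y_*)/8}$ at time $t_*$ where $y\ge y_*+2\rho$. Elsewhere
$\phi_\xi\le ce^{\nu y_*}$. As $\nu\le K/4$, we obtain $\Phi_\xi(t_*)\le cNe^{\nu y_*}$. Therefore
\[
b(t_*)\le\beta(t_*)\le y_*+\nu^{-1}\log(cN)<y_*+L/\nu.
\]
This forces $y_*=r_0$. Since $Kr_0/2\ge5L$, statement (2) follows from \eqref{decay}. Finally,
\eqref{lam} gives $\lambda(0)\le cL/\nu+c_1(3\nu T+G(-3T))$. Letting $T\to0$, we get
$\lambda(0)=0$, which proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid} at interior points]
Let $\mathcal R$ be the set of $x\in\Omega(x_0,R)$ for which $(x,0)$ is regular. By (F2) it is
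open, connected and of full measure. Suppose that $\omega(\cdot,0)$ vanishes to infinite order at
$x_1\in\mathcal R$. Differentiating \eqref{vort} in $x$, integrating in $t$ and using induction
on $n$, we get $|\nabla^j\omega(x_1,t)|\le C_{j,n}|t|^n$ for all $j$ and $n$. By Taylor's formula
(F3) applies, so $\omega(\cdot,0)=0$ near $x_1$. Such points $x_1$ thus form a nonempty open and
closed subset of $\mathcal R$. Hence $\omega(\cdot,0)=0$ on $\mathcal R$.

Suppose that there is an interior singular point at time $0$, and choose $\xi\in\mathcal R$ very
close to it. Rescale and translate so that $\xi=(0,0,8)$ and the nearest singular point at time
$0$ is at distance $1-d/16$ from $\xi$. The new solution is suitable in the full cylinder
$Q((\xi,0),8)$, and \eqref{H} holds with $\mathcal C=\{\xi\}$. This contradicts
Proposition \ref{key}(1).
\end{proof}

\section{Local regularity near the flat part of the boundary}

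\subsection{Pressure estimates}

We need to propagate a Morrey bound from one time slice to the final time. For related
estimates in the interior, see \cite{KMT}.

\begin{pro}\label{forward}
Let $(u,p)$ be a suitable weak solution in $Q(z_0,R)$, with $z_0$ as in Corollary \ref{cor}, and
assume condition (b) of that corollary. Put $r_k=\sqrt{-t_k}/2$. Then, for large $k$,
\[
C(z_0,r_k)\le c(M)M^{3/2},\qquad D(z_0,r_k)\le c(M),
\]
where $c(M)$ is a nondecreasing function of $M$.
\end{pro}

\begin{proof}
Write $\tau=-t_k$, $I=]-\tau,0[$ and $\Omega_r=\Omega(x_0,r)$. Consider the scale invariant
quantities
\[
e(r)=\frac1r\Big(\sup_I\int_{\Omega_r}|u|^2+\int_I\!\int_{\Omega_r}|\nabla u|^2\Big),\qquad
\pi(r)=r^{-11/10}\|p-[p]_{\Omega_r}\|_{L_{2,5/4}(\Omega_r\times I)}.
\]
We claim that, for $\theta\le1/64$ and $\sqrt\tau/\theta\le r\le R/2$,
\begin{align}
e(\theta r)&\le c_3M+c_\theta(\tau/r^2)^{1/5}(e+e^{3/2}+\pi e^{1/2})(r),\label{eit}\\
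\pi(\theta r)&\le c\theta\,\pi(r)+c_\theta(e^{1/2}+e)(r),\label{pit}
\end{align}
with a universal $c_3$. By scaling, let $r=1$. Start the local energy inequality at $t_k$, with
a time independent cut-off between the radii $\theta$ and $2\theta$. The integrals of $|u|^2$,
$|u|^3$ and $|u||p-[p]_{\Omega_1}|$ over $\Omega_1\times I$ are at most $\tau e$,
$c\tau^{1/4}e^{3/2}$ and $\tau^{1/5}\pi e^{1/2}$. This proves \eqref{eit}.

For \eqref{pit}, fix a smooth domain $\mathcal G$ with
$\Omega_{3/4}\subset\mathcal G\subset\Omega_1$. A cut-off and Bogovskii's operator on
$\Omega_{3/4}\setminus\overline\Omega_{1/2}$ give a solenoidal field $a\in L_2(\mathcal G)$ with
zero normal trace, such that $a=u(t_k)$ in $\Omega_{1/2}$ and $\|a\|_2^2\le ce(1)$. Let $(V,q)$
be the Stokes flow in $\mathcal G$ with zero boundary values, $V(t_k)=a$ and
$[q]_{\mathcal G}=0$. At a fixed time, solve the Neumann problem $\Delta\psi=q$,
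$\partial_n\psi=0$. Since $\partial_tV$ is orthogonal to gradients,
\[
\|q\|_2^2=-\int_{\mathcal G}\Delta V\cdot\nabla\psi
=\int_{\mathcal G}\nabla V:\nabla^2\psi-\int_{\partial\mathcal G}\partial_nV\cdot\nabla\psi
\le c\|V\|_{W^1_2}^{1/2}\|V\|_{W^2_2}^{1/2}\|q\|_2.
\]
This gives the known bound $\|q(t)\|_2\le c(t-t_k)^{-3/4}\|a\|_2$. Hence
$\|q\|_{L_{2,5/4}}+\|V\|_{W^{1,0}_2}\le c\|a\|_2$ on $\mathcal G\times I$. The pair $(u-V,p-q)$,
extended by zero to $t<t_k$, solves the Stokes system in $Q(z_0,1/2)$ with force
$-1_I\,u\cdot\nabla u$. The $L_{6/5,4/3}$ norm of this force is at most $ce(1)$. Now
\eqref{pit} follows from Lemma \ref{stokes}, since $\frac32+\frac56-\frac{11}{10}>1$.

Local regularity for the Stokes system (\cite{S09}, \cite[Theorem 2.5]{SS}) gives
$\nabla p\in L_{6/5,5/4}(Q(z_0,R/2))$. So $\pi(R/2)\to0$ as $k\to\infty$. The local energy
inequality gives $e(R/2)\le c_3M+o(1)$. Fix $\theta$ with $c\theta\le1/2$ in \eqref{pit}, and put
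$M'=2c_3M$. By induction, the bounds
\[
e(r)\le M',\qquad \pi(r)\le2c_\theta(\sqrt{M'}+M')
\]
hold at $r=\theta^jR/2$ as long as $r\ge c(M)\sqrt\tau$. Since $re(r)$ is nondecreasing, we get
$e(r)\le c(M)M$ for all $r\in[r_k,R/2]$. This proves the bound for $C$.

It remains to improve the time integrability of the pressure. Let $\chi(t)$ vanish for
$t\le-\tau$ and equal $1$ for $t\ge-\tau/4$, with $0\le\chi\le1$ and $|\chi'|\le c/\tau$. The
pair $(\chi u,\chi p)$ solves the Stokes system with force $\chi'u-\chi u\cdot\nabla u$. After
rescaling a radius $r\ge\sqrt\tau$ to $1$, this force has $L_{9/8,3/2}$ norm at most
$c(M)(r^2/\tau)^{1/3}$. By Lemma \ref{stokes}, the quantity
\[
\hat P(r)=\tau^{1/3}r^{-2}\|\chi(p-[p]_{\Omega_r})\|_{L_{3/2}(\Omega_r\times I)}
\]
satisfies $\hat P(\theta r)\le c\theta^{5/6}\hat P(r)+c_\theta c(M)$ for
$\sqrt\tau/\theta\le r\le R/2$. Also $\hat P(R/2)\to0$ as $k\to\infty$. Iteration with a small
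$\theta$ gives $P(z_0,r_k)\le c\hat P(r_k)\le c(M)$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid} at boundary points}

After translating and rescaling, $(u,p)$ is suitable in $Q^+(8)$ and the point in question is
the origin. By Section 2, all interior points at time $0$ are regular and $\omega(\cdot,0)=0$.
Hence Proposition \ref{key}(2) applies with $\mathcal C=\{(\xi',1):|\xi'|\le1\}$.

Let $h=2\eta/\nu_k$ and $w=\chi u(\cdot,t_k)$, where $\chi\in C_0^\infty(B(0,1))$ equals $1$ on
$B(0,1/2)$. The no-slip condition gives
\begin{equation}\label{layer}
\|w(\cdot,x_3)\|^2_{L_2(\R^2)}\le h\|\nabla w\|_2^2\le ch\,g(t_k)\le c\eta\qquad(0<x_3\le h).
\end{equation}
In $H=\{x_3>h\}$ we have $|\omega(\cdot,t_k)|\le1$ on the support of $\chi$. So $\dv w$ and
$\curl w$ have $L_2(H)$ norms at most $cN^{1/2}$. Write $w=w_1+w_2$ in $H$, where $w_2$ is the
Poisson extension of $w(\cdot,h)$. Then $w_1$ has zero trace, and
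\[
\int_H|\nabla w_1|^2=\int_H\nabla w:\nabla w_1=\int_H\dv w\,\dv w_1+\curl w\cdot\curl w_1.
\]
Thus $\|\nabla w_1\|_2^2\le cN$ and $\|w_1(\cdot,x_3)\|^2_{L_2(\R^2)}\le cNx_3$. The Poisson
kernel is a contraction on $L_2(\R^2)$. Together with \eqref{layer}, this gives
$\|w(\cdot,x_3)\|^2_{L_2(\R^2)}\le c\eta+cNx_3$ for all $x_3>0$. Consequently
\[
\int_{B^+(r)}|u(x,t_k)|^2dx\le c\eta r\qquad\text{for }0<r\le\eta/N\text{ and all large }k.
\]
Proposition \ref{forward}, with $R=\eta/N$ and $M=c\eta\le1$, gives $C(0,r_k)\le c\eta^{3/2}$
and $D(0,r_k)\le c$ for large $k$. For small $\eta$, (F1) shows that the origin is regular. \qed

\subsection{Proof of Theorem \ref{main}}

The argument is the same for balls and half balls. Suppose that $(v^k,p^k)$ satisfy
\eqref{size} and \eqref{small} with $\eps=1/k$, but not the conclusion. By the local energy
inequality and the Aubin--Lions lemma, a subsequence converges to a pair $(u,p)$ in the
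following sense. For every $R<2$, $v^k\to u$ in $L_3(Q^+(R))$, $p^k\rightharpoonup p$ in
$L_{3/2}(Q^+(R))$, and $v^k(\cdot,0)\rightharpoonup u(\cdot,0)$ in $L_2(B^+(R))$. The limit is a
suitable weak solution in each $Q^+(R)$.

Regular points are stable under this convergence (compare \cite{RS,AB}). Indeed, let $z=(x,0)$
be a regular point of $u$. Choose a small $R$, with $R\le x_3$ if $x_3>0$, such that
$C(z,r')\le\eps_0/2$ for $u$ and all $r'\le R$. By \eqref{size} we can then choose $r\le R$ such
that $rP(z,R)\le R$ for every $p^k$. For large $k$, Lemma \ref{epsreg} applies to $v^k$. So the
$v^k$ are H\"older continuous and uniformly bounded in $Q(z,r/2)$. If $x_3>0$, their gradients
are uniformly bounded there as well.

In particular, $v^k(x,0)\to u(x,0)$ at every interior regular point, and hence almost
everywhere. So either alternative in \eqref{small} implies that $u(\cdot,0)$ vanishes on a set
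of positive measure. At a density point of this set that is regular, $u(\cdot,0)$ vanishes to
infinite order. By Theorem \ref{rigid}, all points of $\overline{B^+(1)}\times\{0\}$ are
regular for $u$. By stability and a finite covering, there is $\tau>0$ such that, for large $k$,
the $v^k$ are H\"older continuous and uniformly bounded in the closure of
$B^+(1)\times]-\tau,0[$. This is a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
In both cases there are $r_k\to0$ with $(C+D)(z_0,2r_k)\le c(M)$; in case (b) we use
Proposition \ref{forward}. Rescale $Q(z_0,2r_k)$ to radius $2$ and subtract the mean of the
pressure. Then \eqref{size} holds with constant $4c(M)$. Put $\eps_1=\eps(4c(M),1)$. For large
$k$, Chebyshev's inequality shows that the rescaled final velocity exceeds $\eps_1$ on a subset
of the unit ball or half ball of measure at most $1$. Since $|B^+(1)|>2$, Theorem \ref{main}
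applies. The last assertion follows from
$r^{-2}\int_{\Omega(x_0,r)}|f|\le c\|f\|_{L^{3,q}(\Omega(x_0,r))}$, where the right hand side
tends to zero if $q<\infty$.
\end{proof}

\begin{corollary}\label{besov}
Let $(v,p)$ be a suitable weak solution in every bounded cylinder whose closure lies in
$\R^3\times]0,T]$. If $v\in L_\infty(0,T;\dot B^{-1}_{\infty,q}(\R^3))$ with $q<\infty$, then
every point of $\R^3\times]0,T]$ is regular.
\end{corollary}

\begin{proof}
Fix $z_0$. Seregin and Zhou \cite[Theorem 1.2]{SZ} proved that $A$, $E$ and $C$ stay bounded as
$r\to0$ when $v\in L_\infty(\dot B^{-1}_{\infty,\infty})$. By \eqref{Pdecay}, so does $D$. By
weak continuity, $f=v(\cdot,t_0)\in\dot B^{-1}_{\infty,q}$. For a test function $\varphi$, the
Littlewood--Paley decomposition gives
\[
|\langle rf(x_0+r\,\cdot),\varphi\rangle|\le
c(\varphi)\sum_j2^{-j}\|\dot\Delta_jf\|_\infty\min\{2^jr,(2^jr)^{-1}\}\to0\qquad(r\to0).
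\]
These rescaled functions are bounded in $L_2(B(0,1))$, so they tend to zero in
$W^{-1}_2(B(0,1))$. The second alternative in Theorem \ref{main} applies.
\end{proof}

\section{Appendix: Weighted energy and Carleman estimates}

\begin{proof}[Proof of Lemma \ref{stokes}]
We may assume that $[q]_{\Omega(x,1)}=0$. If $x_3\ge1/16$, let $\mathcal G=B(x,1/16)$. Otherwise
let $\bar x=(x_1,x_2,0)$, and let $\mathcal G$ be a translate of a fixed smooth domain, with
$\Omega(\bar x,1/2)\subset\mathcal G\subset\Omega(\bar x,3/4)$. Let $(w_1,q_1)$ solve the Stokes
system in $\mathcal G$ with force $f$, zero initial and boundary values, and
$[q_1]_{\mathcal G}=0$. Maximal regularity \cite{GS} and the embedding $W^1_s\subset L_n$ give
$\|w_1\|_{W^{1,0}_{s,l}}+\|q_1\|_{L_{n,l}}\le c\|f\|_{L_{s,l}}$. The pair
$(w_2,q_2)=(w-w_1,q-q_1)$ solves the homogeneous system, and
\[
\|\nabla q_2\|_{L_{18,l}(Q(z,1/32))}\le c\big(\|w_2\|_{W^{1,0}_{s,l}}+\|q_2\|_{L_{s,l}}\big),
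\]
with norms over $\mathcal G$ on the right. In the first case this holds because $q_2$ is
harmonic. In the second it is Seregin's local boundary estimate
\cite[Theorems 2.3 and 2.5]{SS}. By the Poincar\'e and H\"older inequalities on the convex set
$\Omega(x,\theta)$, we have
$\|q_2-[q_2]_{\Omega(x,\theta)}\|_{L_n}\le c\theta^{\frac3n+\frac56}\|\nabla q_2\|_{L_{18}}$.
Adding the contribution of $q_1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{front}]
We drop the index $\xi$ and write $\bar f=Jf$. Put $\Pi=p+|u|^2/2$ and $F=u\times\omega$. Then
$\partial_tu-\Delta u+\nabla\Pi=F$ and $\Delta\Pi=\dv F$. The local energy inequality reads
\[
(\partial_t-\Delta)\tfrac12|u|^2+|\nabla u|^2+\dv(\Pi u)\le0.
\]
All spatial derivatives of $\bar u$ are bounded, and those of $\partial_t\bar u$ lie in
$L_{\infty,3/2}$. So the product rule applies to $u\cdot\bar u$ and $|\bar u|^2$. Combining the
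resulting identities with the last inequality, we get, in distributions on $\{y>\rho\}$,
\begin{equation}\label{mLEI}
(\partial_t-\Delta)\tfrac12|m|^2+|\nabla m|^2+\dv\big((\Pi-\bar\Pi)m\big)
\le-F\cdot\bar u-\bar F\cdot m.
\end{equation}
Moreover,
\begin{equation}\label{obar}
\partial_t\bar\omega=\Delta\bar\omega+\curl\bar F,\qquad \Pi-\bar\Pi=\dv(k_\rho*F).
\end{equation}
Let $\mathcal D=\int\phi|\nabla m|^2$, and write $\|f\|_{(i)}$ for the $L_2$ norm of
$e^{\nu y/2}f$ over $\{y>i\rho\}$. The Lipschitz function $\phi$ vanishes for $y\le3\rho$, and it
satisfies $|\nabla\phi|\le\nu e^{\nu y}$ and $\phi\le e^{\nu y}\le\phi+e^3$. By \eqref{mform},
\[
\|m\|_{(2)}^2+\rho^2\|\bar\omega\|_{(2)}^2\le c\Phi,\qquad
\|\nabla m\|_{(2)}^2+\|\omega\|_{(2)}^2\le c(\mathcal D+g+\nu^2\Phi).
\]
The kernels $\nu\nabla k_\rho$, $j_\rho$ and $\rho\nabla j_\rho$ are supported in
$\overline B(0,\rho)$ and have $L_{6/5}$ norms at most $c\nu^{1/2}$. The weight changes by a
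bounded factor over a distance $\rho$. Young's inequality and
$\|e^{\nu y/2}F\|_{L_{3/2}(y>2\rho)}\le\|u\|_6\|\omega\|_{(2)}$ therefore give
\[
\nu\|\Pi-\bar\Pi\|_{(3)}+\|\bar F\|_{(3)}+\rho\|\curl\bar F\|_{(3)}
\le c(\nu g)^{1/2}\|\omega\|_{(2)},\qquad
\rho\|\Delta\bar\omega\|_{(3)}\le c\nu\|\omega\|_{(2)}.
\]
For the remaining term we use $(\bar u\times\omega)\cdot\bar u=0$, which implies
\[
F\cdot\bar u=\big(\tfrac12\nabla|m|^2-\dv(m\otimes m)+m\times\bar\omega\big)\cdot\bar u.
\]
We have $\nu|\bar u|+|\nabla\bar u|\le c\nu^{3/2}g^{1/2}\le c(\nu^2+\nu g)$. So an integration by
parts gives $|\int\phi F\cdot\bar u|\le c(\nu^2+\nu g)\Phi$.

Test \eqref{mLEI} with $\phi$, and the first equation in \eqref{obar} with
$\rho^2\phi\bar\omega$. The Laplacian in \eqref{mLEI} contributes at most
$\nu\|m\|_{(3)}\|\nabla m\|_{(3)}$. We obtain, in distributions in time,
\[
\tfrac12\Phi'+\mathcal D\le
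c(\nu^2+\nu g)^{1/2}\Phi^{1/2}(\mathcal D+g+\nu^2\Phi)^{1/2}+c(\nu^2+\nu g)\Phi.
\]
Since $\Phi\ge1$, this yields $\Phi'+\mathcal D\le c_1\nu(\nu+g)\Phi$. The function $\Phi$ is
right continuous at admissible times and lower semicontinuous at all times. Gronwall's lemma
gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hopf}]
We use the Carleman inequality of \cite[Proposition 6.1]{ESS}. With $h(s)=se^{(1-s)/3}$, it
states that, for $k>0$ and $f\in C_0^\infty(\R^3\times]0,2[)$,
\[
\int h^{-2k}e^{-|x|^2/4s}\Big(\frac ks|f|^2+|\nabla f|^2\Big)\le
c\int h^{-2k}e^{-|x|^2/4s}|\partial_sf+\Delta f|^2.
\]
Let $f(x,s)=\omega(\xi+\vartheta x,-\vartheta^2s)$, $a=(1-d/4)/\vartheta$ and
$a'=(1-d/8)/\vartheta$. In this proof the constants $C$ depend on $u$ but not on $\xi$ or $k$.
For small $\vartheta$, \eqref{vort} gives $|\partial_sf+\Delta f|\le C\vartheta(|f|+|\nabla f|)$
in $B(0,a')\times[0,2]$. By \eqref{H} and \eqref{vort}, $f$ and $\nabla f$ are $O(s^n)$ there for
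every $n$. So we may apply the inequality, with $k\ge2$, to $f$ times a cut-off that equals $1$
on $B(0,a)\times[0,3/2]$ and vanishes near $|x|=a'$ and $s=2$. Fix $\vartheta$ so small that the
lower order terms are absorbed. The cut-off errors lie where $|x|\ge a$ or $s\ge3/2$. Hence
\[
\int_0^1\!\!\int_{B(0,a)}h^{-2k}e^{-|x|^2/4s}|f|^2\le C\sup_{0<s\le2}h(s)^{-2k}e^{-a^2/4s}.
\]
Given a small $s_1$, define $k$ by $8ks_1(1-s_1/3)=a^2$. Then the supremum is attained at $s_1$.
If $|x_1|\le a-s_1$, the weight on the left changes by at most a factor $C$ on
$B(x_1,s_1)\times[s_1,s_1+s_1^2]$. The local $L_2$--$L_\infty$ estimate on this cylinder gives
\[
|f(x_1,s_1)|\le Cs_1^{-5/2}\exp\Big(-\frac{a^2-|x_1|^2}{8s_1}\Big).
\]
For $d/2\le y\le1$ we have $(1-d/4)^2-(1-y)^2\ge y/4$. In the original variables this gives
$|\omega|\le C|t|^{-5/2}e^{-y/(32|t|)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
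We shall choose large constants $M_1$, $M_2$, $M_3$ in this order, then $\delta$, and then $K$.
In this proof $c$ may depend on $c_2$, but not on these five parameters. The letter $\ell$ runs
over the powers of two in $[16,K]$; there are at most $2L$ of them. Let $\tau_0$ be the power of
two in $[\sqrt\delta\sigma^{-2},2\sqrt\delta\sigma^{-2}[$. Note that
$L/\sigma\le\sqrt\delta\,\tau_0$. We work in the open set
\[
\mathcal O=\{0<\zeta<dK,\ |t|<\kappa K/4\}\cap
\big(\{|t|<\tau_0\}\cup\{\zeta>M_2(\sigma|t|+L/\sigma)\}\big),
\]
where $M_2\ge2c_2$. By (ii) and (iii), all its points are regular.

\emph{Step 1: the weight.} Let $h_\ell(t)=\ell\sup_{B'}[|U(t)|]_{B'}^2$, where $B'$ runs over
the balls of radius $\ell/4$ in $B(0,R)$. Each of these means is at most $U^{**}(|B'|)$, where
$U^{**}$ is the running average of the decreasing rearrangement of $|U(t)|$. By Hardy's
inequality, $\sum_\ell h_\ell\le c\|U\|^2_{L^{6,2}}$. Put
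\[
H_\ell(t)=h_\ell(t)+h_\ell(-t)\quad\text{if }|t|<\min\{\ell/(M_2\sigma),\kappa K/4\},
\]
and $H_\ell(t)=0$ otherwise. By (i), the sum $H=\sum_\ell H_\ell$ satisfies, for all $\tau>0$,
\begin{equation}\label{Hb}
\int_{-\tau}^\tau H\le c\sigma\tau,\qquad
\int e^{-|t-s|/(30\tau)}H(s)\,ds\le c\sigma(|t|+\tau).
\end{equation}
With $\langle t\rangle=\sqrt{1+t^2}$, define
\[
a_\ell(t)=\exp\Big(-\frac{\sqrt{\ell^2+t^2}}{15\ell}\Big),\qquad
b_\ell(t)=a_\ell(t)\exp\Big(\frac{\langle t\rangle}{30\ell}\Big),\qquad F_\ell=b_\ell*H_\ell.
\]
Then $b_\ell\le e^{-|t|/(30\ell)}$. Differentiating the logarithms gives
\begin{equation}\label{ab}
|a_\ell'|\le\frac{a_\ell}{15\ell},\quad a_\ell''\ge-\frac{a_\ell}{15\ell^2},\quad
|b_\ell'|\le\frac{b_\ell}{15\ell},\quad
\Big|b_\ell''-\frac{b_\ell}{30\ell\langle t\rangle^3}\Big|\le\frac{b_\ell}{15\ell^2}.
\end{equation}
Let $n_\ell=M_3\sigma\ell+\ell/8$ if $\ell\in\{\tau_0,\kappa K\}$, and $n_\ell=M_3\sigma\ell$
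otherwise. For $\zeta\ge0$ set
\[
\psi_j(\zeta,t)=\sum_\ell\ell^{-j}e^{-\zeta/\ell}\big(n_\ell a_\ell(t)+M_1F_\ell(t)\big),
\qquad \Psi=\zeta+\psi_0(\zeta,t)-\psi_0(0,0).
\]
We claim that, for $|t|<\kappa K/4$,
\begin{align}
\psi_1&\le1/2,\label{slope}\\
\Psi&\le\zeta+1-M_2\sigma|t|
-2^{-15}\big(\tau_01_{\{|t|\ge\tau_0/8\}}+\kappa K1_{\{|t|\ge\kappa K/8\}}\big).\label{upper}
\end{align}

If $\ell\ge M_2\sigma|t|/2$, we use the bound $F_\ell/\ell\le c\sigma(1+|t|/\ell)$ from
\eqref{Hb}. For smaller $\ell$, the function $H_\ell$ is supported in $\{|s|\le|t|/2\}$ and has
integral at most $c\ell/M_2$. In that case $F_\ell/\ell\le cM_2^{-1}e^{-|t|/(60\ell)}$ and
$\ell\le|t|$. Summing, we get
\[
\psi_1\le\tfrac14+2M_3\delta+cM_1(M_2^{-1}+\delta).
\]
This gives \eqref{slope} for $M_2$ large and $\delta$ small.

For \eqref{upper}, note first that $\sum_{\ell<|t|}F_\ell(t)\le c\sigma|t|$, by \eqref{Hb} with
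$\tau=|t|$. If $\ell\ge|t|$, we use that $F_\ell$ is even and that
$|b_\ell''(s)|\le\ell^{-2}e^{-|s|/(30\ell)}+\ell^{-1}\langle s\rangle^{-3}$. By \eqref{Hb},
\[
|F_\ell(t)-F_\ell(0)|\le|t|\int_0^{|t|}|F_\ell''|\le c\sigma|t|\,\frac{|t|+1}\ell.
\]
Hence $\sum_\ell(F_\ell(t)-F_\ell(0))\le c\sigma|t|$. Next, $a_\ell(0)-a_\ell(t)$ is nonnegative,
and it is at least $2^{-12}$ if $|t|\ge\ell/8$. We use this for $\ell=\tau_0$, for
$\ell=\kappa K$ and, when $|t|\ge2$, for the $\ell$ in $]4|t|,8|t|]$. Since $\psi_0$ decreases
in $\zeta$, the choice $M_3=2^{12}(cM_1+M_2)$ gives \eqref{upper}.

\emph{Step 2: the Carleman inequality.} Put
\[
\Theta=\psi_2+M_1\sum_\ell\frac{e^{-\zeta/\ell}}{30\ell}\,
\big(b_\ell\langle\cdot\rangle^{-3}\big)*H_\ell.
\]
The functions $\Psi$ and $\log\Theta$ are Lipschitz in $(x,t)$ with universal constants, and
$\Theta\le1$. The term $\ell=\kappa K$ shows that $\Theta\ge1/(64\kappa K)=256/K$ in
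$\mathcal O$. We claim that, for $f\in C_0^\infty(\mathcal O)$,
\begin{equation}\label{carl}
\int\Theta e^{2\Psi}|f|^2\le2\int e^{2\Psi}|\partial_tf-\Delta f|^2.
\end{equation}
Let $w=e^\Psi f$, $V=\Psi_t+|\nabla\Psi|^2$, $X=\partial_t+2\nabla\Psi\cdot\nabla$ and
$S=\Delta+V$. Then $e^\Psi(\partial_t-\Delta)f=(X+\Delta\Psi)w-Sw$. Expanding the square and
integrating the cross term by parts, we get
\[
\int e^{2\Psi}|\partial_tf-\Delta f|^2\ge
\int|Sw|^2+4\nabla^2\Psi(\nabla w,\nabla w)+(XV-\Delta^2\Psi)|w|^2.
\]
By \eqref{slope}, $k=2\Psi_\zeta=2-2\psi_1$ lies in $[1,2]$. By \eqref{ab},
\[
XV=\Psi_{tt}+2k\Psi_{\zeta t}+k^2\Psi_{\zeta\zeta}\ge
(\Theta-\psi_2)+\Big(k^2-\frac{2k}{15}-\frac1{15}\Big)\psi_2\ge\frac45\Theta.
\]
The function $\Psi$ is radial, and $|x|\ge K/4$ in $\mathcal O$. The eigenvalues of
$\nabla^2\Psi$ are $\psi_2\ge0$ and $-\Psi_\zeta/|x|\ge-4/K$. Also
$|\Delta^2\Psi|\le\psi_4+4\psi_3/|x|\le\Theta/20$. Since $|V|\le2$, we have
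$\int|\nabla w|^2\le\int3|w|^2+|Sw|^2$. So the right hand side above is at least
$\int(\frac34\Theta-48/K)|w|^2$, and \eqref{carl} follows.

\emph{Step 3: the coefficients.} Put $\mu=|U|^2+|\nabla U|^2$. By \eqref{vort},
\[
|\partial_tW-\Delta W|^2\le\mu(|W|^2+|\nabla W|^2).
\]
Let $Q^*=B^*\times I^*\subset\mathcal O$ be a parabolic cylinder of radius $2$. We claim that
\begin{equation}\label{mu}
\int_{I^*}\sup_{B^*}\mu\,dt\le\frac c{M_1}\inf_{Q^*}\Theta.
\end{equation}
Suppose first that $\zeta>M_2(\sigma|t|+L/\sigma)$ at a point $(x,t)\in Q^*$, and take
$\ell\in[\zeta,2\zeta[$. Then (ii) holds in $B(x,\ell/4)$ at time $t$, and
$|t|<\ell/(M_2\sigma)$. Interior estimates for Poisson's equation give
$\mu(x,t)\le cH_\ell(t)/\ell+cK^{-2}$. At most two values of $\ell$ occur in $Q^*$. For each of
them, the definition of $\Theta$ gives $\ell^{-1}\int_{I^*}H_\ell\le cM_1^{-1}\inf_{Q^*}\Theta$.
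Also $K^{-2}\le\Theta/K$. At the other points of $Q^*$ we have $|t|<\tau_0$ and
$\zeta\le M_2(\sigma+\sqrt\delta)\tau_0\le\tau_0$. There $\Theta\ge1/(64\tau_0)$, and (iii) gives
$\mu\le c\delta^{1/4}\Theta$. This proves \eqref{mu}.

For large $M_1$ the right hand side of \eqref{mu} is at most $1$. Let $Q'=B'\times I'$ be the
cylinder of radius $1$ with the same top centre as $Q^*$. The local energy estimates for $W$ and
$\nabla W$, together with Gronwall's lemma, give
$\sup_{I'}\int_{B'}|W|^2+|\nabla W|^2\le c\int_{Q^*}|W|^2$. Hence
\begin{equation}\label{local}
\begin{split}
\int_{Q'}e^{2\Psi}(|W|^2+|\nabla W|^2)&\le c\int_{Q^*}e^{2\Psi}|W|^2,\\
\int_{Q'}e^{2\Psi}|\partial_tW-\Delta W|^2&\le\frac c{M_1}\int_{Q^*}\Theta e^{2\Psi}|W|^2.
\end{split}
\end{equation}

\emph{Step 4: conclusion.} We measure distances in $\R^4$. Let $\chi$ be a cut-off with bounded
derivatives, equal to $0$ within distance $10$ of $\R^4\setminus\mathcal O$ and to $1$ beyond
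distance $20$. Let $\mathcal N$ be the part of $\mathcal O$ within distance $30$ of
$\R^4\setminus\mathcal O$. By approximation, \eqref{carl} applies to $\chi W$. Cover the support
of $\chi$ by cylinders $Q'$ whose doubles $Q^*$ have bounded overlap, and use \eqref{local}.
This gives
\[
\int_{\mathcal O}\Theta e^{2\Psi}|W|^2\le\frac c{M_1}\int_{\mathcal O}\Theta e^{2\Psi}|W|^2
+c\int_{\mathcal N}e^{2\Psi}|W|^2.
\]
The integrals are finite by (i). We fix $M_1$ so that the first term on the right is absorbed.
Every point of $\mathcal N$ satisfies at least one of the following:
\begin{itemize}
\item $\zeta\le30$;
\item $|t|\ge\kappa K/8$;
\item $|t|\ge\tau_0/8$ and $\zeta\le M_2\sigma|t|+M_2\sqrt\delta\,\tau_0+60$;
\item $\zeta\ge dK/2$.
\end{itemize}
In the first three cases \eqref{upper} gives $\Psi\le61$, because $\zeta<2^{-15}\kappa K$ and
$M_2\sqrt\delta\le2^{-15}$. In the last case (iv) and \eqref{upper} give $e^\Psi|W|\le e$. With
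(i) we obtain $\int_{\mathcal N}e^{2\Psi}|W|^2\le cK^4$, and so
$\int_{\mathcal O}e^{2\Psi}|W|^2\le cK^5$.

By \eqref{slope} and \eqref{ab}, $\Psi\ge\zeta/2-1$ for $|t|\le4$. By (iii), the local
$L_2$--$L_\infty$ estimate applies to $W$ there. It gives $|W(x,0)|\le cK^{5/2}e^{-\zeta/2}$ for
$3\le\zeta\le dK/2$. For larger $\zeta$ the conclusion follows from (iv).
\end{proof}

\end{document}
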